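\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title{A short proof of uniqueness\\ for the critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short, elementary proof of a theorem of Masmoudi and Planchon:
finite energy weak solutions of the defocusing quintic wave equation in 3D
are unique if they satisfy two local energy inequalities. The proof is a
direct $L^1$ estimate for the difference of the nonlinear terms. A separate,
less elementary argument shows that the two inequalities can be dropped.
\end{abstract}

\section{Introduction and statement of results}

This note concerns the Cauchy problem on $\R^3$
\begin{equation}\label{eq:nlw}
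\Box u+u^5=0,\qquad (u,\partial_tu)|_{t=0}=(\phi_0,\phi_1)\in\dot H^1\times L^2,
\end{equation}
where $\Box=\partial_t^2-\Delta$ and all functions are real valued.
Segal \cite{Se} obtained global weak solutions, and Grillakis \cite{Gr} global
smooth ones. For finite energy data, Shatah and Struwe \cite{SS} constructed
a global solution and proved that it is unique in a class defined by a
space-time norm; see also \cite{BG,Stru}. In higher dimensions no such norm is
needed for solutions which are continuous in the energy space
\cite{Pl,BCLPZ}. In dimension three, Masmoudi and Planchon \cite{MP} replaced
the norm by two local energy inequalities. We know of no proof of their theorem
other than the original one, and our purpose is to give a simpler one.

A \emph{weak solution} is a distributional solution of \eqref{eq:nlw} such that
\[
u[t]:=(u(t),\partial_tu(t))\in L^\infty_{\rm loc}([0,\infty);\dot H^1\times L^2),
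\]
where $\dot H^1\subset L^6$ as usual. Since
$\partial_t^2u=\Delta u-u^5\in L^\infty_{\rm loc}(\dot H^{-1})$, the map
$t\mapsto u[t]$ has a weakly continuous representative, which we always use.
We write $\partial=(\partial_t,\nabla)$, $\|\cdot\|_p$ for the norm of
$L^p(\R^3)$, and $e(u)=|\partial u|^2/2+u^6/6$.

\subsection{The local energy condition}

The two hypotheses of \cite{MP} involve fixed constants $C_0,\alpha\ge1$.
The first is that, for all $x_0\in\R^3$ and $0\le s\le t\le t_0$,
\begin{equation}\label{eq:energy}
\int_{B(x_0,t_0-t)}e(u(t))\,dx\le C_0\int_{B(x_0,\alpha(t_0-s))}e(u(s))\,dx .
\end{equation}
The second bounds the flux through forward cones, and is defined in \cite{MP}
by regularization. Fix $\rho\in C_0^\infty(\R^3)$ with $\rho\ge0$ and
$\int\rho=1$, and let $u_n$ be the convolution of $u$ in space with
$n^3\rho(n\,\cdot)$. It is locally Lipschitz in $(t,x)$. Its restriction to the
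forward cone with vertex $(s,y)$ is
\[
f_n(z)=u_n(s+|z|,y+z),\qquad z\in\R^3,
\]
and $\nabla f_n=\nabla u_n+\frac z{|z|}\partial_tu_n$ is the tangential
gradient. The hypothesis is that, for all $y\in\R^3$ and $0\le s<T$,
\begin{equation}\label{eq:flux}
\limsup_{n\to\infty}\int_{|z|<T-s}\Big(\frac{|\nabla f_n|^2}2+\frac{f_n^6}6\Big)dz
\le C_0\int_{B(y,\alpha(T-s))}e(u(T))\,dx .
\end{equation}
A different normalization of the surface measure or of the tangential
derivatives only changes $C_0$.

\subsection{The main result}

\begin{theorem}[Masmoudi--Planchon]\label{th:main}
Let $u$ and $v$ be weak solutions of \eqref{eq:nlw} with the same data.
If each of them satisfies \eqref{eq:energy} and \eqref{eq:flux}, then $u=v$.
\end{theorem}

The proof in \cite{MP} is by duality. One regularizes the potential in the
equation for $u-v$, solves a backward problem by a fixed point in $L^\infty$,
shows that its solution is smooth and compactly supported, uses it as a test
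function, and removes the regularization. The fixed point rests on an estimate
in the manner of J\"orgens \cite{Jo}: through a local Hardy inequality, the flux
controls the integral of $u^4/|z|$ over a cone.

We take this cone integral from \cite{MP}, but we have no dual problem to solve.
The observation is that $u^5-v^5$ is integrable in space, although $u^5$ and
$v^5$ need not be. The transpose of the $L^\infty$ estimate of \cite{MP} can
therefore be applied directly to this function, and it gives
\[
\|u^5-v^5\|_{L^1_{t,x}}\le\tfrac12\,\|u^5-v^5\|_{L^1_{t,x}}
\]
on a short time interval. Moreover, the cone integral is now needed only for
almost every vertex, so no uniformity in $n$ has to be checked. One integration
by parts takes the place of Hardy's inequality.

Sections \ref{sec:cone} and \ref{sec:proof} contain the whole proof of
Theorem \ref{th:main}. Apart from basic real analysis, they use only the
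fundamental solution of $\Box$.

Section \ref{sec:uncond} is an independent complement. There we show that, with
heavier tools, both hypotheses can be removed.

\begin{theorem}\label{th:uncond}
Every weak solution of \eqref{eq:nlw} is the Shatah--Struwe solution. In
particular, two weak solutions with the same data coincide.
\end{theorem}

This question is described as open in \cite{LMS}, where sub-quintic
nonlinearities are treated. The analogous statement for the Schr\"odinger
equation was recently proved by Chen, Holmer and Shen \cite{CHS}, and we borrow
one step from them. Unlike the proof of Theorem \ref{th:main}, the proof of
Theorem \ref{th:uncond} relies on Strichartz's estimate and on the global theory
of \cite{SS}.

\section{An estimate on cones}\label{sec:cone}

\begin{proposition}\label{pr:cone}
Let $u$ be a weak solution satisfying \eqref{eq:energy} and \eqref{eq:flux},
and let $t_*\ge0$. Then
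\[
\kappa_u(T):=\esssup_{t_*<s<T,\ y\in\R^3}\ \int_{|z|<T-s}u(s+|z|,y+z)^4\,\frac{dz}{|z|}
\]
tends to $0$ as $T\downarrow t_*$.
\end{proposition}

\begin{proof}
Let $f$ be Lipschitz on $B=B(0,R)$, and set $\Phi(f)=\int_B(|\nabla f|^2+f^6)$.
The vector field $X=z/|z|-z/R$ vanishes on $\partial B$, and satisfies $|X|\le1$
and $\operatorname{div}X=2/|z|-3/R$. Integrating by parts, then using
$2ab\le a^2+b^2$ and H\"older's inequality, we get
\begin{equation}\label{eq:ibp}
\int_B\frac{f^4}{|z|}=-2\int_Bf^3\,X\cdot\nabla f+\frac3{2R}\int_Bf^4
\le\Phi(f)+3\,\Phi(f)^{2/3}.
\end{equation}

Now let $t_*<s<T$, and take $f=f_n$ and $R=T-s$. By \eqref{eq:flux}, followed by
\eqref{eq:energy} between the times $t_*$ and $T$ with $t_0=T+\alpha(T-s)$,
\[
\limsup_{n\to\infty}\Phi(f_n)\le\eta(T):=
6C_0^2\sup_{x_0\in\R^3}\int_{B(x_0,\alpha(1+\alpha)(T-t_*))}e(u(t_*))\,dx .
\]
Since $e(u(t_*))\in L^1(\R^3)$, we have $\eta(T)\to0$ as $T\downarrow t_*$.

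Finally, $u_n\to u$ almost everywhere in space-time. By Fubini's theorem, for
almost every vertex $(s,y)$ we thus have $f_n(z)\to u(s+|z|,y+z)$ for almost
every $z$. Fatou's lemma and \eqref{eq:ibp} give
$\kappa_u(T)\le\eta(T)+3\eta(T)^{2/3}$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

Set $w=u-v$, $F=v^5-u^5$ and $V=\frac52(u^4+v^4)$, so that
\[
\Box w=F,\qquad |F|\le V|w| .
\]
On bounded time intervals, $w(t)=\int_0^t\partial_tw$ is bounded in $L^2$ as well
as in $L^6$, hence in $L^3$, and $V(t)$ is bounded in $L^{3/2}$. Therefore
$F\in L^1((0,T)\times\R^3)$ for every $T$.

Extend $w$ and $F$ by zero to $t<0$. Since $w$ has zero data, $\Box w=F$ holds
in $\mathcal D'(\R^4)$. Convolution with the forward fundamental solution
$\delta(t-|x|)/(4\pi|x|)$ gives, for almost every $(t,x)$,
\begin{equation}\label{eq:kirchhoff}
w(t,x)=\frac1{4\pi}\int_{\R^3}F(t-|z|,x-z)\,\frac{dz}{|z|}.
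\end{equation}

Let $t_*\ge0$ be the largest time such that $F=0$ almost everywhere in
$\{t<t_*\}$, and suppose that it is finite. Let $T>t_*$ and
$S=(t_*,T)\times\R^3$. We insert \eqref{eq:kirchhoff} into $|F|\le V|w|$ and
integrate over $S$. By Tonelli's theorem and the translation
$(s,y)=(t-|z|,x-z)$,
\begin{align*}
\int_S|F|
&\le\frac1{4\pi}\int_S|F(s,y)|\int_{|z|<T-s}V(s+|z|,y+z)\,\frac{dz}{|z|}\,ds\,dy\\
&\le\frac5{8\pi}\big(\kappa_u(T)+\kappa_v(T)\big)\int_S|F| .
\end{align*}
By Proposition \ref{pr:cone}, the factor in front of the last integral is at most
$1/2$ when $T$ is close to $t_*$. The integral is finite, so $F=0$ on $S$, which
contradicts the definition of $t_*$. Hence $F\equiv0$, that is, $u=v$. \qed

\section{Removing the local energy condition}\label{sec:uncond}

We now prove Theorem \ref{th:uncond}, using two published results.

The first is Strichartz's estimate \cite{Stri}, combined with the energy estimate
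and Duhamel's formula. Let $I$ be a compact interval and $a\in I$. If
$\psi[a]\in\dot H^1\times L^2$ and $\Box\psi\in L^1(I;L^2)$, then
\begin{equation}\label{eq:str}
\|\partial\psi\|_{L^\infty(I;L^2)}+\big\||D|^{1/2}\psi\big\|_{L^4(I\times\R^3)}
\lesssim\|\partial\psi(a)\|_2+\|\Box\psi\|_{L^1(I;L^2)} .
\end{equation}
Here and below, implicit constants are absolute. By Sobolev's inequality, the
left side also controls $\|\psi\|_{L^4(I;L^{12})}$.

The second is the theorem of Shatah and Struwe \cite{SS} (see also \cite{BG}).
For any data in $\dot H^1\times L^2$, the equation has a solution
$U\in L^5_{\rm loc}(\R;L^{10})$ with $U[\cdot]\in C(\R;\dot H^1\times L^2)$ and
constant energy $\int e(U(t))\,dx$. By \eqref{eq:str},
$U\in L^4_{\rm loc}(\R;L^{12})$.

\subsection{Local space-time integrability}

\begin{proposition}\label{pr:reg}
For every $M>0$ there is $\varepsilon>0$ with the following property. Let $u$ be
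a weak solution with $\|\partial u(t)\|_2\le M$ on $[0,T]$, and let $t_0\in[0,T]$
satisfy
\[
\limsup_{t\to t_0,\ t\in[0,T]}\|u(t)-u(t_0)\|_6<\varepsilon .
\]
Then $u\in L^4(J;L^{12})$ for some interval $J$ which is a neighborhood of $t_0$
in $[0,T]$.
\end{proposition}

The usual bootstrap is not available, since no Strichartz norm of $u$ is known to
be finite. We work instead at frequency $N$ on intervals of length $L/N$, where
all norms are finite, and bootstrap in $L$. Frequency-dependent time intervals
are a familiar device; see \cite{BC,BGT}.

\begin{proof}
Choose $\lambda>0$ with $\|(|u(t_0)|-\lambda/2)_+\|_6\le\varepsilon$. Then choose a
compact interval $J$, a neighborhood of $t_0$ in $[0,T]$, on which
$\|u(t)-u(t_0)\|_6\le\varepsilon$ and such that $\int_J\lambda^2\|u\|_6^3\,dt\le1$.
The function $h=|u|\mathbf 1_{|u|>\lambda}$ is at most $2(|u|-\lambda/2)_+$, so
$\|h(t)\|_6\le4\varepsilon$ on $J$.

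Let $P_N$ be the Fourier multiplier $\chi(\xi/N)$, where $\chi$ is smooth and
radial, $0\le\chi\le1$, $\chi=1$ for $|\xi|\le1$, and $\chi=0$ for $|\xi|\ge2$.
We have
\[
|u|^5\le\lambda^2|u|^3+8h\,|P_Nu|^4+8h\,|u-P_Nu|^4 .
\]
Write $u^5$ as a sum of three functions bounded by these three terms. Apply
$\|P_N\|_{L^2\to L^2}\le1$ to the first two, and
$\|P_N\|_{L^1\to L^2}\lesssim N^{3/2}$ to the third. By H\"older's inequality,
on $J$,
\begin{equation}\label{eq:nonlin}
\|P_N(u^5)\|_2\le\lambda^2\|u\|_6^3
+C\varepsilon\big(\|P_Nu\|_{12}^4+N^{3/2}\|u-P_Nu\|_{24/5}^4\big),
\end{equation}
with $C$ absolute.

For $L>0$ define
\[
g(L)=\sup\big\{\|P_N(u^5)\|_{L^1(I;L^2)}:\ N>0,\ I\subset J
\text{ an interval},\ |I|\le L/N\big\}.
\]
Bernstein's inequality gives $\|P_N(u^5)\|_2\lesssim N\|u^5\|_{6/5}\lesssim NM^5$,
and every interval can be cut in two. Hence
\begin{equation}\label{eq:double}
g(L)\lesssim LM^5,\qquad g(2L)\le2g(L).
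\end{equation}

Fix $L$, $N$ and $I\subset J$ with $|I|\le L/N$, and put $A=M+g(L)$. For $k\ge0$,
cut $I$ into $2^k$ equal intervals and apply \eqref{eq:str} to $P_{2^kN}u$ on each.
At each starting time we use the a priori bound $\|\partial u\|_2\le M$. Summing
fourth powers, we obtain
\begin{equation}\label{eq:pieces}
\big\||D|^{1/2}P_{2^kN}u\big\|_{L^4(I\times\R^3)}\lesssim2^{k/4}A .
\end{equation}
The case $k=0$ gives $\|P_Nu\|_{L^4(I;L^{12})}\lesssim A$. Next,
$(P_{2K}-P_K)u=(1-P_K)P_{2K}u$ has frequencies in $K\le|\xi|\le4K$. By Bernstein's
inequality,
\[
\|(P_{2K}-P_K)u\|_{24/5}\lesssim K^{-3/8}\big\||D|^{1/2}P_{2K}u\big\|_4 .
\]
Since $P_Ku(t)\to u(t)$ in $L^6$ as $K\to\infty$, we may sum over $K=2^{k-1}N$,
$k\ge1$. The gain $3/8$ exceeds the loss $1/4$ in \eqref{eq:pieces}, so
\[
\|u-P_Nu\|_{L^4(I;L^{24/5})}\lesssim\sum_{k\ge1}(2^kN)^{-3/8}\,2^{k/4}A
\lesssim N^{-3/8}A .
\]
Integrating \eqref{eq:nonlin} over $I$ and taking the supremum, we find an
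absolute constant $C_1$ such that
\[
g(L)\le1+C_1\varepsilon\,(M+g(L))^4\qquad\text{for all }L>0 .
\]

Take $\varepsilon=C_1^{-1}(M+4)^{-4}$. Then $g(L)\le4$ implies $g(L)\le2$.
By \eqref{eq:double}, $g(L)\le2$ for small $L$, and $g(L)\le2$ implies
$g(2L)\le4$, hence $g(2L)\le2$. Thus $g(L)\le2$ for all $L$. Choosing $I=J$ and
$L=N|J|$, we get $\|P_Nu\|_{L^4(J;L^{12})}\lesssim M+2$ for every $N$. It remains
to let $N\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{th:uncond}}

We follow the idea of \cite{CHS} of starting from a time of almost maximal
energy. Let $u$ be a weak solution, fix $T>0$, and set
\[
M=1+\sup_{[0,T]}\|\partial u(t)\|_2,\qquad
\E(t)=\int e(u(t))\,dx,\qquad \E^*=\sup_{[0,T]}\E<\infty .
\]
As $t\to t_0$ in $[0,T]$, weak continuity gives
$\liminf\|u(t)\|_6\ge\|u(t_0)\|_6$, and therefore
\[
\limsup\|\partial u(t)-\partial u(t_0)\|_2^2
=\limsup\|\partial u(t)\|_2^2-\|\partial u(t_0)\|_2^2\le2\big(\E^*-\E(t_0)\big).
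\]
By Sobolev's inequality, there is $\delta>0$ such that Proposition \ref{pr:reg}
applies at every $t_0\in[0,T]$ with $\E(t_0)>\E^*-\delta$.

Pick one such time $t_1$, and let $U$ be the Shatah--Struwe solution with
$U[t_1]=u[t_1]$. The set $Z=\{t\in[0,T]:u[t]=U[t]\}$ is nonempty, and it is closed
by weak continuity. Let $t_0\in Z$. Since $U$ conserves energy,
$\E(t_0)=\E(t_1)>\E^*-\delta$. Hence $u\in L^4(J;L^{12})$ for an interval $J$ which
is a neighborhood of $t_0$ in $[0,T]$. On $J$, the difference $w=u-U$ satisfies
\[
\|\Box w\|_2\lesssim\big(\|u\|_{12}^4+\|U\|_{12}^4\big)\|w\|_6
\lesssim\big(\|u\|_{12}^4+\|U\|_{12}^4\big)\|\partial w\|_2 ,
\]
and the coefficient is integrable in time. As $w[t_0]=0$, the energy estimate and
Gronwall's lemma give $J\subset Z$. So $Z$ is also open in $[0,T]$, and $u=U$
on $[0,T]$.

In particular $u\in L^4(0,T;L^{12})$. The same Gronwall argument, started at $t=0$,
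identifies $u$ on $[0,T]$ with the Shatah--Struwe solution with data
$(\phi_0,\phi_1)$. Since $T$ is arbitrary, the theorem follows. \qed

\begin{thebibliography}{99}

\bibitem{BC} H.~Bahouri and J.-Y.~Chemin,
\'Equations d'ondes quasilin\'eaires et estimations de Strichartz,
\emph{Amer. J. Math.} 121 (1999), 1337--1377.

\bibitem{BG} H.~Bahouri and P.~G\'erard,
High frequency approximation of solutions to critical nonlinear wave equations,
\emph{Amer. J. Math.} 121 (1999), 131--175.

\bibitem{BCLPZ} A.~Bulut, M.~Czubak, D.~Li, N.~Pavlovi\'c and X.~Zhang,
Stability and unconditional uniqueness of solutions for energy critical wave
equations in high dimensions,
\emph{Comm. Partial Differential Equations} 38 (2013), 575--607.

\bibitem{BGT} N.~Burq, P.~G\'erard and N.~Tzvetkov,
Strichartz inequalities and the nonlinear Schr\"odinger equation on compact
manifolds, \emph{Amer. J. Math.} 126 (2004), 569--605.

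\bibitem{CHS} X.~Chen, J.~Holmer and S.~Shen,
Uniqueness of global weak solutions for the defocusing energy-critical NLS,
arXiv:2611.14175 (2026).

\bibitem{Gr} M.~Grillakis,
Regularity and asymptotic behaviour of the wave equation with a critical
nonlinearity, \emph{Ann. of Math.} 132 (1990), 485--509.

\bibitem{Jo} K.~J\"orgens,
Das Anfangswertproblem im Gro{\ss}en f\"ur eine Klasse nichtlinearer
Wellengleichungen, \emph{Math. Z.} 77 (1961), 295--308.

\bibitem{LMS} C.~Liu, F.~Meng and C.~Sun,
Well-posedness and attractors for the sub-quintic weakly damped wave equation
with low-regularity forcing on $\R^3$, arXiv:2611.11146 (2026).

\bibitem{MP} N.~Masmoudi and F.~Planchon,
On uniqueness for the critical wave equation,
\emph{Comm. Partial Differential Equations} 31 (2006), 1099--1107;
arXiv:math/0603085.

\bibitem{Pl} F.~Planchon,
On uniqueness for semilinear wave equations,
\emph{Math. Z.} 244 (2003), 587--599.

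\bibitem{Se} I.~E.~Segal,
The global Cauchy problem for a relativistic scalar field with power interaction,
\emph{Bull. Soc. Math. France} 91 (1963), 129--135.

\bibitem{SS} J.~Shatah and M.~Struwe,
Well-posedness in the energy space for semilinear wave equations with critical
growth, \emph{Internat. Math. Res. Notices} (1994), no.~7, 303--309.

\bibitem{Stri} R.~S.~Strichartz,
Restrictions of Fourier transforms to quadratic surfaces and decay of solutions
of wave equations, \emph{Duke Math. J.} 44 (1977), 705--714.

\bibitem{Stru} M.~Struwe,
Uniqueness for critical nonlinear wave equations and wave maps via the energy
inequality, \emph{Comm. Pure Appl. Math.} 52 (1999), 1179--1188.

\end{thebibliography}
\end{document}
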